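\documentclass{amsart}

\usepackage{amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{Elliptic Andrews--Gordon identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rogers--Ramanujan identities, elliptic hypergeometric integrals,
Bailey lemma, Argyres--Douglas theories}

\subjclass[2020]{33D67, 33E05, 11P84, 81T60}

\begin{abstract}
Elliptic analogues are proved of the second Rogers--Ramanujan identity and
of its Andrews--Gordon extension to every odd modulus. They evaluate
elliptic Selberg integrals whose parameters are fractional powers of the
nomes. The results confirm, in all ranks, the predictions of Agarwal,
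Maruyoshi and Song for the Schur limits of their integrals for the
Argyres--Douglas theories $(A_1,A_{2n})$ and $(A_1,D_{2n+1})$.
\end{abstract}

\maketitle

\section{Introduction}
Beginning with the sum of Frenkel and Turaev \cite{FT97} and the beta
integral of Spiridonov \cite{Sp01}, much of the theory of basic
hypergeometric series has been lifted to the elliptic level. The building
blocks of the lifted theory are
\begin{equation*}
\theta(z;p)=(z,p/z;p)_\infty,\qquad
\Gamma(z)=\Gamma(z;p,q)=\prod_{i,j\geq 0}
\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz},
\end{equation*}
and $(z;q,p)_k=\Gamma(q^kz)/\Gamma(z)$ for $k\in\Z$. Repeated arguments and
exponents $\pm$ stand for products, as in $\Gamma(az^\pm)=\Gamma(az)\Gamma(a/z)$.
We assume that $0<\abs{p},\abs{q},\abs{t}<1$, and fix logarithms in order to
define fractional powers. The elliptic gamma function satisfies
\begin{equation}\label{gam}
\Gamma(qz)=\theta(z;p)\Gamma(z),\qquad \Gamma(z)\Gamma(pq/z)=1,\qquad
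\Gamma(z^2)=\prod_{\omega\in\Omega}\Gamma(\omega z),
\end{equation}
where $\Omega=\{\pm1,\pm p^{1/2},\pm q^{1/2},\pm(pq)^{1/2}\}$.

Warnaar \cite{W05} found that even identities which are not very-well-poised
can have elliptic analogues, if the parameters are allowed to depend on $p$
before $p$ is sent to zero. All of his examples terminate. The most famous
non-terminating identities, those of Rogers and Ramanujan, have stayed outside
the theory, and so have the Andrews--Gordon identities \cite{Andrews74}
\begin{equation}\label{AG}
\sum_{k_1\geq\dots\geq k_n\geq 0}
\frac{q^{k_1^2+\dots+k_n^2+k_1+\dots+k_n}}
{(q;q)_{k_1-k_2}\cdots(q;q)_{k_{n-1}-k_n}(q;q)_{k_n}}
=\frac{(q,q^{2n+2},q^{2n+3};q^{2n+3})_\infty}{(q;q)_\infty}.
\end{equation}
Their usual derivation from the Bailey lemma involves limits which do not
exist at the elliptic level, and infinite elliptic series are known to
converge only for special $q$, see \cite{KS23}.

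The natural substitute for an infinite series is an integral. Let
\begin{multline*}
\Delta(z;a_1,\dots,a_m)=\frac{(p;p)_\infty^n(q;q)_\infty^n\Gamma(t)^n}{2^nn!}
\prod_{1\leq i<j\leq n}\frac{\Gamma(tz_i^\pm z_j^\pm)}{\Gamma(z_i^\pm z_j^\pm)}\\
\times\prod_{i=1}^n\frac{\Gamma(a_1z_i^\pm,\dots,a_mz_i^\pm)}{\Gamma(z_i^{\pm2})}
\,\frac{dz_i}{2\pi\mathrm{i}z_i},
\end{multline*}
and let $S_n(a_1,\dots,a_m)$ be the integral of $\Delta$ over the unit torus
$\T^n$, with $S_0=1$. This definition is for $\abs{a_r}<1$. By
\cite[Section 10]{Rains10} the integral extends meromorphically, and
\begin{equation}\label{hol}
S_n(a_1,\dots,a_m)\prod_{i=0}^{n-1}\prod_{r<s}\prod_{k,l\geq0}(1-p^kq^lt^ia_ra_s)
\quad\text{is holomorphic.}
\end{equation}
For six suitably balanced parameters $S_n$ is the elliptic Selberg integral,
which is a product of gamma functions \cite{Rains10}. For eight parameters it
satisfies a system of difference equations of rank $n+1$ \cite{IN19}, and in
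general it cannot be evaluated.

The main result of this paper is that for every $n\geq1$ and $p=t^{2n+3}$
\begin{multline}\label{EAG}
S_n\bigl(\pm t^{1/2},\pm(qt)^{1/2},\pm q^{1/2}t,-t,p\bigr)\\
=\frac{(q,q^{2n+2},q^{2n+3};q^{2n+3})_\infty}{(q;q)_\infty}
\prod_{i=1}^n\frac{\Gamma(t^{2i};p^2,q)}{\Gamma(pt^{2i-1},pt^{2i},pqt^{2i};p^2,q)}.
\end{multline}
Here $\pm a$ denotes the two parameters $a$ and $-a$. The nomes $p$ and $q$ are
both free, and the contour is always $\T^n$. For $n=1$ and $p=t^5$ this is the
elliptic Rogers--Ramanujan identity
\begin{multline*}
\frac{(p;p)_\infty(q;q)_\infty}{2}\int_{\T}
\frac{\Gamma(tz^{\pm2};p^2,q)\Gamma(qt^2z^{\pm2};p^2,q^2)\Gamma(-tz^\pm,pz^\pm)}
{\Gamma(z^{\pm2})}\,\frac{dz}{2\pi\mathrm{i}z}\\
=\frac{1}{(q^2,q^3;q^5)_\infty}\,
\frac{\Gamma(t^2;p^2,q)}{\Gamma(t)\,\Gamma(t^6,t^7,qt^7;p^2,q)}.
\end{multline*}
When $p$ tends to zero \eqref{EAG} turns into \eqref{AG}, as we will see in a
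moment.

The identity \eqref{EAG} comes from physics. Let $\omega_1,\dots,\omega_7$ be the
elements of $\Omega$ other than $(pq)^{1/2}$, put $u=(pq/t)^{1/2}$, and define
\begin{align*}
\cA_n&=S_n(t^{1/2}\omega_1,\dots,t^{1/2}\omega_7,ut^{-2n-1})
\prod_{i=1}^n\frac{\Gamma(t^{2n+2i+2})}{\Gamma(t^{2i})},\\
\cD_n(x)&=S_n(t^{1/2}\omega_1,\dots,t^{1/2}\omega_7,ut^{-2n},ux,u/x)
\prod_{i=1}^n\frac{\Gamma(t^{2n+2i})}{\Gamma(t^{2i})}.
\end{align*}
Up to powers of $p$, the first seven parameters contain both of the quadruples
that underlie the quadratic ${_{12}V_{11}}$ sums of \cite{W05}. By \eqref{gam},
\begin{equation}\label{seven}
\prod_{r=1}^7\Gamma(t^{1/2}\omega_rz^\pm)=\Gamma(tz^{\pm2},uz^\pm),
\end{equation}
so that $\cA_n$ and $\cD_n$ are superconformal indices of $\mathcal{N}=1$
symplectic gauge theories with an adjoint field. Maruyoshi and Song
\cite{MS17a,MS17b} and Agarwal, Maruyoshi and Song \cite{AMS16} argued that these
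theories acquire extra supersymmetry and become the Argyres--Douglas theories
$(A_1,A_{2n})$ and $(A_1,D_{2n+1})$. If so, the integrals must lose all dependence
on $p$ in the so-called Schur limit, and must there equal the characters proposed
by C\'ordova and Shao \cite{CS16}. Explicitly, the prediction is that
\begin{align}
\cA_n&=\frac{(q,q^{2n+2},q^{2n+3};q^{2n+3})_\infty}{(q;q)_\infty}
&&\text{for $p=t^{2n+3}$},\label{SchurA}\\
\cD_n(x)&=\frac{(q^{2n+1}x,q^{2n+1}/x,q^{2n+1};q^{2n+1})_\infty}{(qx,q/x,q;q)_\infty}
&&\text{for $p=t^{2n+1}$}.\label{SchurD}
\end{align}
The evidence for this consists of series expansions in small rank. We know of no
earlier proof of \eqref{SchurA}, even for $n=1$; see \cite{CS26} for recent work
on these integrals. We will prove \eqref{SchurA} and \eqref{SchurD} for all $n$.

The connection with \eqref{EAG} is as follows. For arbitrary $p,q,t$, and with
$\tau=pq/t^{2n+3}$,
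\begin{multline}\label{frame}
\cA_n=S_n\bigl(\pm t^{1/2},\pm(qt)^{1/2},\pm\tau^{1/2}t,-(\tau/q)^{1/2}t,
p(q/\tau)^{1/2}\bigr)\\
\times\prod_{i=1}^n\frac{\Gamma(t^{2n+2i+2},pt^{2i},pqt^{2i};p^2,q)}
{\Gamma(t^{2i};p^2,q)}.
\end{multline}
Taking $\tau=q$ shows that \eqref{EAG} and \eqref{SchurA} are equivalent. If
instead $q$ and $\tau$ are fixed and $p$, and with it $t$, tends to zero, then
\begin{equation}\label{Mac}
\lim_{p\to0}\cA_n=\sum_{k_1\geq\dots\geq k_n\geq0}
\frac{q^{k_1^2+\dots+k_n^2}\,\tau^{k_1+\dots+k_n}}
{(q;q)_{k_1-k_2}\cdots(q;q)_{k_{n-1}-k_n}(q;q)_{k_n}}.
\end{equation}
This is the expected Macdonald index of the $(A_1,A_{2n})$ theory
\cite{Song16,FZ20}, and for $\tau=q$ it is the left side of \eqref{AG}.

The two families of integrals are related by
\begin{equation}\label{res}
\lim_{x\to1/\tau}\frac{\cD_{n+1}(x)}{\Gamma(\tau x)}=\Gamma(\tau)\cA_n,
\end{equation}
with the same $\tau$. Hence \eqref{SchurD} implies \eqref{SchurA}. The other
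residues of \eqref{SchurD} give the remaining Andrews--Gordon products, in which
$q,q^{2n+2}$ are replaced by $q^i,q^{2n+3-i}$.

The proof of \eqref{SchurD} has two parts. First, an elliptic Bailey chain shows
that $\cD_n$ satisfies a $q$-difference equation of order $2n+1$. For
$p=t^{2n+1}$ all but two of its coefficients vanish, leaving
\begin{equation}\label{two}
\cD_n(q^{2n+1}x)=q^{n(2n+1)}x^{2n}\,\cD_n(x).
\end{equation}
This gives \eqref{SchurD} up to a factor that depends on $t$ and $q$. Second, a
determinant of integrals shows that a power of this factor is a function of $t$
times a function of $q$. It is therefore determined by its values at $q=0$ and at
$t=0$. The value at $t=0$ is supplied by \eqref{AG}, so we do not obtain a new
proof of the classical identities.

\section{Proofs of \eqref{frame}, \eqref{Mac} and \eqref{res}}
These three formulae follow rather directly from known results.

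\begin{proof}[Proof of \eqref{frame}]
One of the $E_7$ transformations of Rains \cite[Section 9]{Rains10} states that
for $t^{2n-2}a_1\cdots a_8=p^2q^2$
\begin{equation*}
S_n(a_1,\dots,a_8)=S_n\Bigl(\frac{T}{a_1},\dots,\frac{T}{a_4},
\frac{U}{a_5},\dots,\frac{U}{a_8}\Bigr)
\prod_{i=1}^{n}\prod_{r\leq4<s}\Gamma(t^{i-1}a_ra_s),
\end{equation*}
where $T^2=a_1a_2a_3a_4$ and $TU=pqt^{1-n}$. Apply this to $\cA_n$ with
$a_1,\dots,a_4$ equal to $\pm t^{1/2},\pm(qt)^{1/2}$, and with $T=q^{1/2}t$ and
$U=pq^{1/2}t^{-n}$. The new parameters are those in \eqref{frame}. Write
$\Gamma_2(z)=\Gamma(z;p^2,q)$. Since
$\Gamma(\pm z,\pm q^{1/2}z)=\Gamma_2(z^2)$, the product of gamma functions is
\begin{equation*}
\prod_{i=1}^n\Gamma_2(pt^{2i},pt^{2i},pqt^{2i},pqt^{2i-4n-4}).
\end{equation*}
Now use $\Gamma(z)=\Gamma_2(z,pz)$ and $\Gamma_2(z,p^2q/z)=1$.
\end{proof}

\begin{proof}[Proof of \eqref{Mac}]
Put $p=\tau t^{2n+3}/q$. For small $t$ the eight parameters in \eqref{frame} lie
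in the unit disc, and the right side is a holomorphic function of $t^{1/2}$ at
$t=0$. Its value there is
\begin{equation*}
\frac{(q;q)_\infty^n}{2^nn!}\int_{\T^n}\prod_{i<j}(z_i^\pm z_j^\pm;q)_\infty
\prod_{i=1}^n(z_i^{\pm2},bz_i^\pm;q)_\infty\,\frac{dz_i}{2\pi\mathrm{i}z_i},
\qquad b=(q\tau)^{1/2}.
\end{equation*}
By the dual Cauchy identity for Macdonald polynomials
\cite[VI, (5.4)]{Macdonald95},
\begin{equation*}
\prod_{i=1}^n(bz_i^\pm;q)_\infty=\sum_\lambda(-b)^{\abs{\lambda}}
P_\lambda(z_1^{\pm},\dots,z_n^{\pm};q,0)\,P_{\lambda'}(1,q,q^2,\dots;0,q).
\end{equation*}
The symplectic vanishing integral of Rains and Vazirani \cite{RV07}, with their
$t$ equal to $0$, says that the integral of the first factor $P_\lambda$ against
the remaining density is $1$ if $\lambda=(k_1,k_1,\dots,k_n,k_n)$, and $0$
otherwise. For such $\lambda$ the second factor equals
$\prod_iq^{k_i(k_i-1)}/(q;q)_{k_i-k_{i+1}}$, where $k_{n+1}=0$
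\cite[III.2, Example 1]{Macdonald95}. This gives \eqref{Mac}.
\end{proof}

For $n=1$ the last integral is of the kind used by Garrett, Ismail and Stanton
\cite{GIS99}. The Hall--Littlewood form of the sum goes back to Stembridge
\cite{Stembridge90}.

\begin{proof}[Proof of \eqref{res}]
When $vw$ tends to $1$, the contour of $S_{n+1}(a_1,\dots,a_m,v,w)$ is pinched at
$v^{\pm1}$. Only one variable can contribute a residue, because $\Delta$ vanishes
for $z_i=z_j^{\pm1}$. Hence
\begin{equation*}
\lim_{w\to1/v}\frac{S_{n+1}(a_1,\dots,a_m,v,w)}{\Gamma(vw)}
=\Gamma(t)\,S_n(a_1,\dots,a_m,tv,t/v)\prod_{r=1}^m\Gamma(a_rv^\pm).
\end{equation*}
Take $v=ut^{-2n-2}$ and $w=ux$, so that $vw=\tau x$. The parameter $u/x=u^2v$
cancels $t/v$, and the integral in $\cA_n$ remains. By \eqref{seven} the factor in
front of it is
\begin{equation*}
\Gamma(t,tv^{\pm2},uv^\pm,u^2v^2,u^2)=\frac{\Gamma(\tau,t^{2n+2})}{\Gamma(t^{4n+4})},
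\end{equation*}
which converts the product in $\cD_{n+1}$ into $\Gamma(\tau)$ times the product in
$\cA_n$.
\end{proof}

\section{Proof of \eqref{two}}
We first deform $\cD_n$. For $a=(a_1,\dots,a_8)$ with
$t^{2n-3}a_1\cdots a_8=p^2q^2$ let
\begin{equation*}
G_n(x;a)=S_n(a_1,\dots,a_8,ux,u/x).
\end{equation*}
We show that the $G_n$ form a Bailey chain, then carry a difference equation along
this chain, and finally specialise $a$. We use the notation
\begin{equation*}
\gamma_n=(pq/t^n)^{1/2},\qquad \alpha_r=\frac{pq}{ua_r},\qquad
a_r'=\frac{\gamma_{n+1}\alpha_r}{u}.
\end{equation*}
Then $\alpha_1\cdots\alpha_8=p^2q^2t^{2n+1}$, and $a'$ satisfies the balancing
condition of $G_{n+1}$. The operator of Spiridonov's integral Bailey lemma
\cite{Sp04} is
\begin{equation*}
(M_cf)(x)=\frac{(p;p)_\infty(q;q)_\infty}{2}\int_{\T}
\frac{\Gamma(cx^\pm z^\pm)}{\Gamma(z^{\pm2})}f(z)\,\frac{dz}{2\pi\mathrm{i}z}.
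\end{equation*}

\begin{lemma}\label{chain}
Let $\gamma_{n+1}$, $a_r$ and $\alpha_r$ lie in the unit disc. Up to a nonzero
meromorphic factor that does not depend on $x$,
\begin{equation}\label{step}
G_{n+1}(x;a')=M_{\gamma_{n+1}}\Bigl[G_n(z;a)\prod_{r=1}^8\Gamma(\alpha_rz^\pm)\Bigr](x).
\end{equation}
\end{lemma}

\begin{proof}
For $n=0$ this is the definition of $G_1$. We assume \eqref{step} and deduce the
next case by a double use of one transformation, a device known in physics as
deconfinement \cite{Berkooz95}. Let $I_n(b)$ be the integral $S_n(b)$ with all
factors $\Gamma(t)$ and $\Gamma(tz_i^\pm z_j^\pm)$ deleted. By
\cite[Theorem 3.1]{Rains10}, for $2n+2m+4$ parameters with product $(pq)^{m+1}$,
\begin{equation}\label{Dixon}
I_n(b_1,b_2,\dots)=I_m\bigl((pq)^{1/2}/b_1,(pq)^{1/2}/b_2,\dots\bigr)
\prod_{r<s}\Gamma(b_rb_s).
\end{equation}
Take $\abs{x}=1$, take the $\abs{a_r}$ nearly equal, and take $\abs{t}^{n+2}$
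slightly smaller than $\abs{pq}$. Then $\abs{a_r}$ is close to $\abs{t}^{7/8}$, and
all integrals in the next paragraph are over unit tori.

Put $\gamma=\gamma_{n+1}$, and let $y_1,\dots,y_n$ be the integration variables of
$G_n$ on the right of \eqref{step}. The integral over $z$ is an $I_1$ with
parameters $\gamma x^{\pm1}$, $\alpha_r$ and $uy_i^{\pm1}$. Apply \eqref{Dixon} with
$m=n+2$. The factors $\Gamma(u^2y_i^\pm y_j^\pm)$ and $\Gamma(u\alpha_ry_i^\pm)$ that
arise cancel $\Gamma(ty_i^\pm y_j^\pm)$ and $\Gamma(a_ry_i^\pm)$. We are left with
$\prod_r\Gamma(\gamma\alpha_rx^\pm)\prod_i\Gamma(\gamma ux^\pm y_i^\pm)$ and with an
$I_{n+2}$, in variables $w_k$, whose parameters are $t^{1/2}y_i^{\pm1}$,
$t^{-1/2}a_r$ and $(pq)^{1/2}x^{\pm1}/\gamma$. The integral over $y$ is now an $I_n$
with parameters $t^{1/2}w_k^{\pm1}$ and $\gamma ux^{\pm1}$. Apply \eqref{Dixon} with
$m=1$. This creates the factors $\Gamma(tw_k^\pm w_l^\pm)$, removes the factors that
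couple $x$ to $w$, and leaves an $I_1$ with parameters $uw_k^{\pm1}$ and
$x^{\pm1}/\gamma_{n+2}$. Therefore, up to a factor independent of $x$,
\begin{equation*}
G_{n+1}(x;a')\prod_{r=1}^8\Gamma\Bigl(\frac{pq\,x^\pm}{ua'_r}\Bigr)
=M_{1/\gamma_{n+2}}\bigl[G_{n+2}(z;t^{-1/2}a)\bigr](x).
\end{equation*}

The inversion formula of Spiridonov and Warnaar \cite{SW06} states that
$M_{1/c}M_cf=\Gamma(c^{\pm2})f$. Here $\abs{c}$ is slightly less than $1$, the function
$f(z)=f(1/z)$ is holomorphic in a fixed annulus about $\T$, and $M_{1/c}$ is defined
by analytic continuation. Applying $M_{\gamma_{n+2}}$ and noting that
$a''=t^{-1/2}a$ gives \eqref{step} with $n+1$ in place of $n$. This continues from
$\abs{\gamma_{n+2}}>1$ to $\abs{\gamma_{n+2}}<1$, and then to the whole domain of the
lemma, which is convex in logarithmic coordinates.
\end{proof}

To move difference operators through $M_c$ we encode them by functions of two
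variables. This is a concrete form of Rains' Fourier transform of elliptic
difference operators \cite{Rains16}. Write $\theta(z)=\theta(z;p)$ and
$(z)_k=(z;q,p)_k$. Let $\Theta_d$ be the space of holomorphic functions on $\C^*$ with
$f(1/z)=f(z)$ and $f(pz)=(pz^2)^{-d}f(z)$. It has dimension $d+1$.

We say that a tuple $A=(A_0,\dots,A_d)$ of meromorphic functions on $\C^*$ has
\emph{type} $(d,e,\lambda)$ if
\begin{enumerate}
\item[(i)] $A_k(1/x)=A_{d-k}(x)$ and $A_k(px)=(px^2)^{-e}\lambda^{d-2k}A_k(x)$;
\item[(ii)] $A_k$ has at most simple poles, at the points where
\begin{equation}\label{pts}
q^{k+l-d}x^2=p^m,\qquad 0\leq l\leq d,\quad l\neq k,\quad m\in\Z,
\end{equation}
and $\lambda^{km}A_k+\lambda^{lm}A_l$ is regular at these points.
\end{enumerate}
We say that $A$ has an \emph{$s$-fold zero at $\beta$} if $A_k(q^{-i}/\beta)=0$ for
$0\leq k\leq i<s$. Finally, let
\begin{equation*}
e^d_k(x,z)=(cxz^\pm)_k\,(cz^\pm/x)_{d-k}
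=\frac{\Gamma\bigl(cq^{d/2}(q^{k-d/2}x)^\pm z^\pm\bigr)}{\Gamma(cx^\pm z^\pm)}.
\end{equation*}

\begin{lemma}\label{symbol}
Let $p,q,c,\beta$ be generic and $\lambda=pq^{1-d}/c^2$. The map
\begin{equation*}
A\mapsto P(x,z)=\sum_{k=0}^dA_k(x)\,e^d_k(x,z)
\end{equation*}
is a bijection from the tuples of type $(d,e,\lambda)$ onto
$\Theta_{d+e}\otimes\Theta_d$. For $s\leq d$, the tuple $A$ has an $s$-fold zero at
$\beta$ if and only if
\begin{equation}\label{grid}
P(\beta q^i,\beta q^j/c)=0\qquad\text{for $0\leq j\leq i<s$}.
\end{equation}
\end{lemma}

\begin{proof}
Write $e_k=e_k^d$. We have $e_k(1/x,z)=e_{d-k}(x,z)$, and the quasi-periodicity of
$\theta$ gives $e_k(px,z)=(px^2)^{-d}\lambda^{2k-d}e_k(x,z)$ and
\begin{equation}\label{match}
\lambda^{-km}e_k=\lambda^{-lm}e_l\qquad\text{at the points \eqref{pts}}.
\end{equation}
So (i) and (ii) imply that $P\in\Theta_{d+e}\otimes\Theta_d$.

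The matrix $e_k(x,cxq^j)$, for $0\leq j,k\leq d$, is triangular. Divide its
determinant by the elliptic Vandermonde product of the points $z=cxq^j$. This shows
that the determinant of $e_0,\dots,e_d$ in a fixed basis of $\Theta_d$ is
$\prod_{k<l}\theta(q^{k+l-d}x^2)$ times a function of $x$ without zeros or poles.
Hence every $P$ has a unique expansion, and its coefficients satisfy (i). At each
zero of the determinant the order of vanishing equals the number of relations
\eqref{match}, and these are independent. The inverse matrix thus has a simple pole,
whose residue has image in the span of these relations. This is (ii).

At $x=q^{-i}/\beta$ the coefficients $A_0,\dots,A_i$ vanish if and only if $P$ is
divisible by $(cxz^\pm)_{i+1}$. By the symmetry of $P$ under inversion of either
variable this is \eqref{grid}.
\end{proof}

Inverting both arguments in \eqref{grid} shows that $P(x,z)$ satisfies this condition
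at $\beta$ exactly when $P(z,x)$ satisfies it at
\begin{equation}\label{swap}
\beta'=cq^{1-s}/\beta.
\end{equation}

\begin{proposition}\label{eqn}
Let $d=2n+1$. For generic parameters there is a nonzero tuple $A$ of type
$(d,-2,t^n)$, which depends meromorphically on the parameters and has an $n$-fold
zero at each of the eight points $q^{-d/2}ua_r$, such that
\begin{equation}\label{diff}
\sum_{k=0}^dA_k(x)\,G_n(q^{k-d/2}x;a)=0.
\end{equation}
\end{proposition}

\begin{proof}
Put $[x]=\theta(x^2)/x$. For $n=0$ take $A_0=-A_1=1/[x]$. Suppose that $A$ has been
constructed for $G_n$, and put $\lambda=t^n$. The functions $\tilde A_k=[x]A_k$ satisfy
\begin{equation}\label{tilde}
\tilde A_k(1/x)=-\tilde A_{d-k}(x),\qquad
\tilde A_k(px)=\lambda^{d-2k}\tilde A_k(x).
\end{equation}

We first claim that the adjoint tuple $A_k^*(z)=\tilde A_{d-k}(q^{k-d/2}z)/[z]$ has
type $(d,-2,1/\lambda)$. Property (i) and the location of the poles are immediate.
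Near a point where $q^{k+l-d}z^2=p^m$, put $y=q^{k-d/2}z$ and $y'=q^{l-d/2}z$. By
\eqref{tilde},
\begin{equation*}
\lambda^{-km}A_k^*+\lambda^{-lm}A_l^*
=\frac{\lambda^{-dm}}{[z]}\Bigl(\lambda^{(d-k)m}\tilde A_{d-k}(y)
-\lambda^{lm}\tilde A_l(p^m/y')\Bigr).
\end{equation*}
As $z$ varies, $y$ and $p^m/y'$ pass through the same point in opposite directions.
For $l\neq d-k$ the expression is therefore regular, by (ii) for the pair $(d-k,l)$.
For $l=d-k$ the bracket is regular and vanishes at the point. This proves the claim.

Next let
\begin{equation*}
g_k(z)=z^{-2(2k-d)}q^{-(2k-d)^2/2}\prod_{r=1}^8(\alpha_rz)_{k-n}(\alpha_r/z)_{n+1-k},
\end{equation*}
and put $\mu=\alpha_1\cdots\alpha_8/p^2=q^2t^d$. Then $g_k(1/z)=g_{d-k}(z)$.
Quasi-periodicity gives $g_k(pz)=(pz^2)^{-4}\mu^{d-2k}g_k(z)$, as well as
$\mu^{km}g_k=\mu^{lm}g_l$ when $q^{k+l-d}z^2=p^m$. For $k<n$ the poles of $g_k$ lie at
$z=ua_rq^j$ modulo $p$, where $0\leq j<n-k$. They are cancelled by the zeros of $A_k^*$
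that come from the $n$-fold zeros of $A$. By symmetry the same happens for $k>n+1$. So
$B_k=-g_kA_k^*$ is a tuple of type $(d,2,q^2t^{n+1})$. The factors
$(\alpha_r/z)_{n+1-k}$ give it an $(n+1)$-fold zero at each $q^{-n}/\alpha_r$.

Now take $c=\gamma_{n+1}q^{-(d+2)/2}$. Using Lemma~\ref{symbol} twice, we can write
\begin{equation}\label{kernel}
\sum_{k=0}^dB_k(z)\,e^d_k(z,x)=\sum_{l=0}^{d+2}A'_l(x)\,e^{d+2}_l(x,z)
\end{equation}
for a unique nonzero tuple $A'$ of type $(d+2,-2,t^{n+1})$. By \eqref{swap} it has an
$(n+1)$-fold zero at each $c\alpha_r=q^{-(d+2)/2}ua'_r$.

It remains to show that $A'$ annihilates $G_{n+1}(x;a')$. Let
\begin{equation*}
w(z)=\frac{\prod_r\Gamma(\alpha_rz^\pm)}{\Gamma(z^{\pm2})},\qquad
\hat w(z)=\frac{\prod_r\Gamma(q^{1/2}\alpha_rz^\pm)}{\Gamma(z^{\pm2})}.
\end{equation*}
Since $1/\Gamma(z^{\pm2})=\theta(z^2;p)\theta(z^{-2};q)$, we have
$B_k(z)w(z)=A_{d-k}(y)\hat w(y)$ with $y=q^{k-d/2}z$. Fix $q$. Take the $\abs{a_r}$
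nearly equal, $\abs{t}^{n+2}$ close to $\abs{pq}$, and $p$ very small. Then
$\gamma_{n+1}$, $a_r$ and $\alpha_r$ are all very small. In a wide annulus about $\T$ the
functions $G_n$ and $A_k\hat w$ are holomorphic, the poles of $A_k$ being cancelled by
$\theta(y^{-2};q)$.

Multiply \eqref{kernel} by $\Gamma(cx^\pm z^\pm)w(z)G_n(z;a)$ and integrate over $\T$.
By Lemma~\ref{chain} the right side becomes a nonzero multiple of
$\sum_lA'_l(x)G_{n+1}(q^{l-(d+2)/2}x;a')$. On the left, use $y$ as the variable in the
$k$th term and move the contour back to $\T$. The result is
\begin{equation*}
\int_{\T}\Gamma(cq^{d/2}x^\pm y^\pm)\,\hat w(y)
\sum_{k=0}^dA_{d-k}(y)\,G_n(q^{d/2-k}y;a)\,\frac{dy}{2\pi\mathrm{i}y}=0.
\end{equation*}
The equation for $G_{n+1}$ extends to generic parameters by analytic continuation.
\end{proof}

\begin{proof}[Proof of \eqref{two}]
Let $p$ and $q$ be generic, let $d=2n+1$ and $t=p^{1/d}$, and let
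\begin{equation*}
a^*=(t^{1/2}\omega_1,\dots,t^{1/2}\omega_7,ut^{-2n}).
\end{equation*}
Then $\cD_n(x)$ is a multiple of $G_n(x;a^*)$. Moreover $ua_r^*=(pq)^{1/2}\omega_r$ for
$r\leq7$, and $ua^*_8=q$. By \eqref{hol}, for parameters near $(t,a^*)$ the only
singularities of $G_n$ are simple poles along the divisors
\begin{equation}\label{poles}
x^{\pm1}=t^iua_rp^kq^l,\qquad 0\leq i<n,\quad k,l\geq0.
\end{equation}

Approach $(t,a^*)$ through generic parameters, keeping $p$ and $q$ fixed. The functions
$E_k=A_k\prod_{l\neq k}\theta(q^{k+l-d}x^2)$ are holomorphic and quasi-periodic. Scale $A$
so that their largest modulus on $\abs{p}\leq\abs{x}\leq1$ is $1$. By Montel's theorem a
subsequence converges. The limit is a nonzero tuple $A$ of type $(d,-2,t^n)$ which
satisfies \eqref{diff} for $a=a^*$. In addition $E_k$ vanishes at $x=q^{d/2-i}/ua_r^*$
for $k\leq i<n$.

In $\C^*/p^{\Z}$ the points $ua_r^*$ are the four square roots of $q$ and the four square
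roots of $q^2$. Hence $E_k$ vanishes at all the points \eqref{pts} with $k<l$ and $k+l<d$.
So $A_k$ is regular there, and by (ii) so is $A_l$. By (i) the poles with $k+l>d$ are
absent as well. The remaining poles are zeros of $[x]$, so every $\tilde A_k$ is
holomorphic on $\C^*$.

By \eqref{tilde}, the Laurent series of $\tilde A_k$ can be nonzero only if $t^{n(d-2k)}$
is an integral power of $p=t^d$. Since $2n$ is prime to $d$, this forces $k=0$ or $k=d$.
Up to a common factor $\tilde A_0=x^n$ and $\tilde A_d=-x^{-n}$, and \eqref{diff} becomes
\eqref{two}.
\end{proof}

\section{Proofs of \eqref{EAG}, \eqref{SchurA} and \eqref{SchurD}}
By \eqref{frame} and \eqref{res} it is enough to prove \eqref{SchurD}. Throughout this
section $n\geq1$, $h=2n+1$ and $p=t^h$, unless stated otherwise. Denote the right side of
\eqref{SchurD} by
\begin{equation*}
\chi(x)=\frac{(q^h;q^h)_\infty}{(q;q)_\infty}\,\frac{\theta(x;q^h)}{\theta(x;q)},
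\end{equation*}
and write $\cD_n(x)=\nu G_n(x;a^*)$, where
$\nu=\prod_{i=1}^n\Gamma(pt^{2i-1})/\Gamma(t^{2i})$.

\begin{lemma}\label{C}
We have $\cD_n(x)=C(t,q)\chi(x)$. For fixed $t$ the function $C$ is holomorphic in
$q^{1/2}$ at $q=0$, and for fixed $q$ it is holomorphic in $t^{1/2}$ at $t=0$. Moreover
$C(t,0)=C(0,q)=1$.
\end{lemma}

\begin{proof}
Let $t$ and $q$ be generic. By \eqref{two}, the function $\psi(x)=\theta(x;q)\cD_n(x)$
satisfies $\psi(q^hx)=-\psi(x)/x$. Its set of poles is therefore invariant under
multiplication by $q^{\pm h}$. Each point in \eqref{poles} has the form $\pm t^\alpha q^\beta$.
If $\alpha\neq0$ then $\alpha\beta\geq0$, so the orbit of such a point leaves the set
\eqref{poles} and the point is not a pole of $\psi$. The points with $\alpha=0$ are integral
powers of $q$. They are at most simple poles of $\cD_n$ and are cancelled by $\theta(x;q)$.
So $\psi$ is holomorphic, and hence is a multiple of $\theta(x;q^h)$.

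For small $q$ the integral $\cD_n(1)$ is over $\T^n$, and it is holomorphic in $q^{1/2}$. At
$q=0$ only the parameters $\pm t^{1/2}$ and $\pm(pt)^{1/2}$ survive. Gustafson's integral
\cite{Gustafson90} states that, for $q=0$,
\begin{equation*}
S_n(a_1,\dots,a_4)=\prod_{i=1}^n\frac{(t^{n+i-2}a_1a_2a_3a_4;p)_\infty}
{(t^i;p)_\infty\prod_{r<s}(t^{i-1}a_ra_s;p)_\infty}.
\end{equation*}
For our parameters this equals $\prod_i(pt^{2i-1};p)_\infty/(t^{2i};p)_\infty=1/\nu$. Hence
$C(t,0)=1$.

Finally, take \eqref{res} with $n-1$ in place of $n$, so that $\tau=q$. Since
$\Gamma(q)=(p;p)_\infty/(q;q)_\infty$, it gives
\begin{equation*}
\cA_{n-1}=C(t,q)\,\frac{(q,q^{h-1},q^h;q^h)_\infty}{(q;q)_\infty}.
\end{equation*}
The statements about $t=0$ now follow from \eqref{Mac}, its proof, and \eqref{AG}.
\end{proof}

To pass from the two axes to all $(t,q)$ we show that $C$ separates. Call a nonzero function
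of $t$ and $q$ a \emph{$p$-theta function} if, for some positive integer $m$,
\begin{itemize}
\item it is meromorphic in $(t^{1/m},q^{1/m})$ for $\abs{t}<1$, including $t=0$, and for all
$q\in\C^*$;
\item it is multiplied by a monomial when $q^{1/m}$ is multiplied by a suitable positive
power of $t$.
\end{itemize}
Monomials may have constant coefficients and fractional exponents. Define \emph{$q$-theta
functions} by interchanging $t$ and $q$. Write $F\approx F'$ if $F/F'$ is a $p$-theta function
times a $q$-theta function. For a monomial $z\notin p^{\Z}q^{\Z}$, \eqref{gam} gives
\begin{equation}\label{approx}
\Gamma(pz)\approx\Gamma(qz)\approx\Gamma(z)\approx1/\Gamma(1/z).
\end{equation}

\begin{lemma}\label{sep}
We have $C^{n+1}\approx1$.
\end{lemma}

\begin{proof}
We compute a determinant of values of $G_n$ in two ways. In the first two steps $t$ and $a$
are generic again.

\emph{Step 1: special values of $G_n$.} For integers $k$ and $l$,
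\begin{equation*}
\Gamma(wp^kq^lz^\pm)=\frac{\Gamma(wp^kz^\pm,wq^lz^\pm)}{\Gamma(wz^\pm)}\,
(w^2p^{k-1}q^{l-1})^{-kl}.
\end{equation*}
This has two consequences. The first is
\begin{equation}\label{refl}
G_n(p^kq^l;a)=t^{4nkl}\,G_n(p^kq^{-l};a).
\end{equation}
For the second put $b=a_8/t$ and $c=(a_1,\dots,a_7,b(pq)^{-n})$, so that
$t^{2n-2}c_1\cdots c_8=(pq)^{2-n}$. Let $H_m(p)$ be the space of symmetric functions of
$z_1,\dots,z_n$ that lie in $\Theta_m$ in each variable. Define $H_m(q)$ by interchanging $p$
and $q$. For $f\in H_n(p)$ and $g\in H_n(q)$ let $\langle f,g\rangle=\int fg\,\Delta(z;c)$,
defined by analytic continuation in $c$. Put $x_{k,l}=p^{k+1}q^{l+1}/ua_8$. Then for
$0\leq k,l\leq n$
\begin{equation}\label{val}
G_n(x_{k,l};a)=\kappa\,t^{2nkl}\langle f_l,g_k\rangle,\qquad
f_l=\prod_{i=1}^n(a_8q^{-l}z_i^\pm)_l\,(bq^{-n}z_i^\pm)_{n-l}.
\end{equation}
Here $g_k$ is $f_k$ with $p$ and $q$ interchanged, and $\kappa$ is a monomial that does not
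depend on $k$ or $l$. Both \eqref{refl} and \eqref{val} are identities between integrands.
They hold on $\T^n$ when $u$, respectively $b$, is treated as a small independent parameter,
and they follow in general by analytic continuation and \eqref{hol}.

\emph{Step 2: the determinant for generic parameters.} Let $E(\xi,z;p)=\theta(\xi z^\pm;p)/\xi$.
For eight parameters with $t^{2n-2}b_1\cdots b_8=pq$, the determinant formula of Ito and Noumi
\cite{IN19} can be written as
\begin{multline}\label{IN}
\det_{0\leq k,l\leq n}\int\prod_{i=1}^nE(\xi_k,z_i;p)E(\eta_l,z_i;q)\,\Delta(z;b_1,\dots,b_8)\\
=\Pi\prod_{k<l}E(\xi_k,\xi_l;p)E(\eta_k,\eta_l;q),
\end{multline}
where
\begin{equation*}
\Pi=\prod_{i=1}^n\Bigl(\Gamma(t^i)^2\prod_{r<s}\Gamma(t^{i-1}b_rb_s)\Bigr)^{n+1-i}.
\end{equation*}
We take $(b_1,\dots,b_8)=(a_1,\dots,a_7,b/pq)$. Up to a monomial, \eqref{IN} is then the
determinant of $\langle\,,\rangle$ on $V(p)\times V(q)$, where
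\begin{equation*}
V(p)=H_1(p)\prod_{i=1}^n(c_8z_i^\pm)_{n-1}\subset H_n(p)
\end{equation*}
and $V(q)$ is defined likewise.

We reduce $H_n(p)$ to $V(p)$ by the method of Aomoto, as in \cite{IN19}. Let
$\varphi_0\in\Theta_{n-2}$, and let $\varphi$ be a symmetric function of $n-1$ variables that
lies in $\Theta_n$ in each of them. Define
\begin{equation*}
\nabla(\varphi_0,\varphi)=\sum_{i=1}^n\sum_{y=z_i^{\pm1}}
\frac{\varphi_0(q^{1/2}y)\prod_r\theta(c_ry)}{y^{n+1}\theta(y^2)}
\prod_{j\neq i}\frac{\theta(tyz_j^\pm)}{\theta(yz_j^\pm)}\;
\varphi(z_1,\dots,\widehat{z_i},\dots,z_n).
\end{equation*}
By the balancing condition this has the quasi-periodicity of $H_n(p)$, and by symmetry it has
no poles. So it lies in $H_n(p)$. Let $N(p)$ be the span of these functions.

We have $\langle N(p),g\rangle=0$ for every $g\in H_n(q)$. Indeed, multiply the term $y=z_i$ by
$g\Delta$ and put $z_i=q^{-1/2}w$. The result is a function invariant under $w\mapsto1/w$,
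multiplied by $\theta(w^2;q)/w$, which changes sign. If all $\abs{c_r}<1$, no pole is crossed
in moving the contour to $\abs{w}=1$, and so the integral vanishes. The terms $y=1/z_i$ are
treated in the same way. This argument does not use the balancing condition, and its
conclusion continues analytically to all $c$.

Next we show that $H_n(p)=N(p)\oplus V(p)$. By \eqref{IN} the sum is direct. That it is all of
$H_n(p)$ is an open condition, so it may be checked at $t=1$. There $H_n(p)$ is the $n$th
symmetric power of $\Theta_n$, and $\nabla(\varphi_0,\varphi)$ is the symmetric product of
$\varphi$ with a function $\eta\in\Theta_n$ that depends linearly on $\varphi_0$. For
$0\leq j\leq n-2$, the values $\eta(c_8q^j)$ are related to the values
$\varphi_0(c_8q^{j+1/2})$ by an invertible triangular matrix. So the functions $\eta$ span a
complement of $(c_8z^\pm)_{n-1}\Theta_1$ in $\Theta_n$, which proves the assertion.

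Project the $f_l$ to $V(p)$ and the $g_k$ to $V(q)$, and fix generic constants $\xi_k$ and
$\eta_l$. From \eqref{val} and \eqref{IN} we obtain
\begin{equation}\label{XY}
\det_{0\leq k,l\leq n}\bigl(t^{-2nkl}G_n(x_{k,l};a)\bigr)=XY\Pi.
\end{equation}
By Cramer's rule, $X$ is a rational expression in monomials and in theta functions of nome $p$
evaluated at monomials. Suppose that $q^{1/2}$, $t$ and the $a_r$ are multiplied by integral
powers of $p$, in a way that respects the balancing condition. Then each $f_l$, each basis vector
of $V(p)$ and each $\nabla(\varphi_0,\varphi)$ is multiplied by a monomial that does not involve
$z$. For $\nabla$ the powers of $y$ cancel because of the balancing condition. So $X$ too is
multiplied by a monomial. The same statements hold for $Y$, with $p$ and $q$ interchanged.

\emph{Step 3: specialisation.} Return to $p=t^h$. Apply \eqref{XY} to the parameters
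$te^{\rho_0\epsilon}$ and $a_r^*e^{\rho_r\epsilon}$, and let $\epsilon$ tend to $0$. The constants
$\rho_r$ are generic, subject to the balancing condition and to $ua_8=qe^\epsilon$. By Step 2, the
leading Laurent coefficients of $X$ and $Y$ in $\epsilon$ are a $p$-theta function and a $q$-theta
function respectively.

Write $G^*=G_n(\,\cdot\,;a^*)=C\chi/\nu$ and $m=k+1$, and consider $G_n$ at $x=p^mq^le^\zeta$ as a
function of $(\zeta,\epsilon)$. For $l\leq0$ no divisor \eqref{poles} passes through the origin.
For $l\geq1$ the only one is $\zeta=\epsilon$. Since $G^*$ is regular at $p^mq^l$, we then have
\begin{equation*}
(\zeta-\epsilon)G_n=\zeta\,G^*(p^mq^l)-\epsilon R+\text{terms of higher order}
\end{equation*}
for some $R$. Taking $\zeta=0$ and using \eqref{refl} gives $R=t^{4nml}G^*(p^mq^{-l})$. The point
$x_{k,l}$ corresponds to $\zeta=-\epsilon$. Hence, for all $l\geq0$,
\begin{equation*}
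\lim_{\epsilon\to0}G_n(x_{k,l})=\tfrac12\bigl(G^*(p^mq^l)+t^{4nml}G^*(p^mq^{-l})\bigr).
\end{equation*}
After removing $q$-theta functions from the rows and columns, the left side of \eqref{XY} thus
tends to
\begin{equation*}
\Bigl(\frac{C}{\nu}\Bigr)^{n+1}
\det_{\substack{1\leq m\leq n+1\\0\leq l\leq n}}
\bigl(t^{ml}\theta(t^{hm}q^l;q^h)+q^lt^{-ml}\theta(t^{hm}q^{-l};q^h)\bigr).
\end{equation*}
Under $t\mapsto qt$ each row of this determinant is multiplied by a monomial. At $q=0$ the
determinant equals $2\det(t^{ml}-t^{m(h-l)})$, a nonzero Weyl denominator of type $\mathrm{B}_{n+1}$.
So it is a $q$-theta function, and \eqref{XY} gives
\begin{equation}\label{CPi}
C^{n+1}\approx\nu^{n+1}\Pi.
\end{equation}

It remains to evaluate $\Pi$ at $\epsilon=0$. Modulo $p^{\Z}q^{\Z}$, the $21$ products $b_rb_s$ with
$r<s\leq7$ run three times through $t\omega$, where $\omega\in\Omega\setminus\{1\}$. The seven
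products $b_rb_8$ run once through $\Omega\setminus\{1\}$. None of the arguments in $\Pi$ lies in
$p^{\Z}q^{\Z}$, because $h$ is odd. By \eqref{gam} we have
$\prod_{\omega\neq1}\Gamma(\omega z)=\Gamma(z^2)/\Gamma(z)$, which equals $1/2$ at $z=1$. So by
\eqref{approx}
\begin{equation*}
\Pi\approx\prod_{i=1}^n\frac{\Gamma(t^{2i})^{4n-4i+3}}{\Gamma(t^i)^{h-2i}}.
\end{equation*}
Since $\Gamma(t^i)\Gamma(t^{h-i})\approx1$, the factor $\Gamma(t^i)^{h-2i}$ is unchanged up to
$\approx$ by $i\mapsto h-i$. Its product over $i=1,\dots,n$ may therefore be replaced by its product
over $i=2,4,\dots,2n$. This gives $\Pi\approx\prod_i\Gamma(t^{2i})^{2n+2}$. In the same way
$\nu\approx\prod_i\Gamma(t^{2i})^{-2}$, and the lemma follows from \eqref{CPi}.
\end{proof}

\begin{proof}[Proof of \eqref{SchurD}]
By Lemma~\ref{sep} we have $C^{n+1}=XY$, where $X$ is a $p$-theta function and $Y$ a $q$-theta
function. Fix a generic $t$. By Lemma~\ref{C}, the function $X=C^{n+1}/Y$ is meromorphic at $q=0$ in
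a root of $q$. Its logarithmic derivative $q\,\partial_q\log X$ is therefore holomorphic there. This
derivative changes only by a constant when $q$ is multiplied by a suitable positive power of $t$, so
its Taylor series is constant. Hence $X$ is a power of $q$ times a function of $t$. By the same
argument $Y$ is a power of $t$ times a function of $q$.

It follows that $C(t,q)^{n+1}=f(t)g(q)$. Since $C(t,0)=1$, the function $f$ is constant, and so $C$
does not depend on $t$. Therefore $C(t,q)=C(0,q)=1$.
\end{proof}

\end{document}
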